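\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\Q}{\mathcal Q}
\newcommand{\X}{\mathcal X}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Poincar\'e--Einstein fillings of symmetric spheres]{Poincar\'e--Einstein fillings of $O(p+1)\times O(q+1)$ symmetric spheres of positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

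\begin{abstract}
We solve the Dirichlet problem at infinity for Einstein metrics on the ball $B^{n+1}$, $n=p+q+1\ge 3$, for all boundary metrics $dz^2+F^2g_{S^p}+G^2g_{S^q}$ with $(F/G)'>0$. There is no smallness assumption. The class contains every $O(p+1)\times O(q+1)$-invariant metric of positive sectional curvature on $S^n$, and also metrics of negative Yamabe type. The filling is unique among invariant fillings whose two orbit radii are coordinates on the orbit space. On $B^4$ it is unique among all invariant fillings. The proof shows that one profile function determines the whole metric, and that the Einstein system is equivalent to a scalar elliptic equation for it.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A basic problem of conformal geometry, and of the AdS/CFT correspondence \cite{FG,Wi}, is to decide which conformal classes occur at infinity of an Einstein metric. The first case is the sphere as boundary of the ball. We begin with the definitions.

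\begin{defn}[Poincar\'e--Einstein filling, cf.\ \cite{BH,GL}]
Let $\hat g$ be a smooth metric on $S^n$, $n\geq 3$. A smooth metric $g$ on $B^{n+1}$ is a \emph{filling} of $[\hat g]$ if $\Ric_g=-ng$ and, in some collar $[0,\epsilon)\times S^n$, it differs from $g_\infty=x^{-2}(dx^2+\hat g)$ by $O(x^\delta)$ in $C^{1,\alpha}(g_\infty)$ for some $\delta>0$.
\end{defn}

By Theorem \ref{reg} below, such a metric is conformally compact in the usual sense. Throughout, $p,q\ge1$, $N=p+q$ and $n=N+1$. \emph{Invariant} refers to the linear action of $O(p+1)\times O(q+1)$.

\begin{defn}[monotone metrics]
An invariant metric on $S^n$ has the form
\begin{equation}\label{ghat}
\hat g=dz^2+F(z)^2g_{S^p}+G(z)^2g_{S^q},\qquad z\in[0,z_{\max}],
\end{equation}
with $F(0)=G(z_{\max})=0$. It is \emph{monotone} if $F'G-FG'>0$.
\end{defn}

\begin{defn}[unfolded fillings]
Let $\Sigma\subset B^{n+1}$ be the disc fixed by $O(p)\times O(q)$. Over an open quadrant $\Sigma^+$, an invariant metric has the form
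\[
g=g_\Sigma+\phi_1^2g_{S^p}+\phi_2^2g_{S^q}.
\]
The radius $\phi_i$ extends smoothly to $\Sigma$, odd in the $i$th variable and even in the other. Write $d\phi_1\wedge d\phi_2=J\,dA$, oriented so that $J=1$ at the origin. We call $g$ \emph{unfolded} if $J>0$ everywhere.
\end{defn}

Graham and Lee \cite{GL} filled all conformal classes close to the round one. Their theorem was extended to other nondegenerate backgrounds in \cite{Bi,Le}. On $B^4$ much is also known away from the round class. Anderson \cite{An} developed a degree theory for boundary metrics of positive scalar curvature, and Chang and Ge \cite{CG} filled a neighborhood of definite size. Recently Mazurowski, Wang, Yao and Zhou \cite{MWYZ} filled positive classes pulled back from lens spaces; see also \cite{Lo}. Li and Liu \cite{LL} and Chang and Liu \cite{CL} obtained large families of four-dimensional fillings from Toda type equations. There the conformal infinity is determined implicitly.

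These large-data results are four-dimensional. For $n\ge4$, the fillings on the ball known to us either belong to finite-dimensional families, such as those with homogeneous boundary \cite{Li}, or are perturbative \cite{CGJQ,Le}. Some hypothesis is needed: Gursky and Han \cite{GH} found positive classes on $S^7$ that have no filling on $B^8$.

Our approach comes from Ricci flow. Daskalopoulos, Du, Sesum and Zhao \cite{DDSZ} study ancient solutions whose time slices are the metrics \eqref{ghat} of positive curvature. Following Brendle \cite{Br}, they take a radius as coordinate and its squared gradient as unknown. They observe that the second fiber enters the resulting equation with a good sign. They also prove, by differentiating the equation of one profile, that it determines the other. We show that both observations have counterparts for Einstein metrics of cohomogeneity two, and that together they solve the filling problem for these boundary metrics.

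\subsection{Main results}

\begin{theorem}[existence and uniqueness of unfolded fillings]\label{main}
Let $\hat g$ be a monotone metric on $S^n$. Then $[\hat g]$ has an unfolded filling on $B^{n+1}$, and any two unfolded fillings are equivariantly isometric. In particular, every $O(p+1)\times O(q+1)$-invariant metric of positive sectional curvature on $S^n$ is the conformal infinity of a Poincar\'e--Einstein metric on $B^{n+1}$.
\end{theorem}

The last assertion holds because $F'',G''<0$ and $F'(z_{\max})=G'(0)=0$ give $F'>0>G'$ on $(0,z_{\max})$. Monotone classes can also have negative Yamabe constant (Remark \ref{yamabe}). The main interest of the existence statement lies in the dimensions $n\geq4$.

The next result is the analogue of the principle in \cite{DDSZ} that $G$ determines $F$. Let $E_1,E_2$ be the Euler vector fields of the factors of $\R^{p+1}\times\R^{q+1}$ and let $E=E_1+E_2$. The hyperbolic metric $g_0$ on this space is given by $g_0^{-1}=g_{\rm Euc}^{-1}+E\otimes E$. For an invariant function $W$, write $W_i=E_iW$ and put
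\begin{equation}\label{gW}
\begin{gathered}
g_W^{-1}=g_0^{-1}+\sum_{i,j}\lambda_{ij}E_i\otimes E_j,\qquad
\lambda_{12}=\lambda_{21}=-W-\frac{W_1}{2p}-\frac{W_2}{2q},\\
\lambda_{11}=\frac{W_2+(q+1)W}{p},\qquad \lambda_{22}=\frac{W_1+(p+1)W}{q}.
\end{gathered}
\end{equation}

\begin{theorem}[one profile determines the metric]\label{lock}
Let $g$ be an unfolded filling. There is an equivariant identification of $B^{n+1}$ with $\R^{p+1}\times\R^{q+1}$ in which $\phi_i$ is the norm on the $i$th factor. In it, $g=g_W$ for
\[
W=\frac1N\Big(|\nabla\log(\phi_1^p\phi_2^q)|^2-N^2-\frac{p^2}{\phi_1^2}-\frac{q^2}{\phi_2^2}\Big).
\]
If $W$ is any smooth invariant function with $g_W^{-1}>0$, then $\Ric_{g_W}=-ng_W$ if and only if $W$ solves the scalar equation \eqref{Q}.
\end{theorem}

In dimension four the condition $J>0$ is automatic.

\begin{theorem}[uniqueness of invariant fillings on $B^4$]\label{four}
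Let $p=q=1$ and let $\hat g$ be monotone. Then every invariant filling of $[\hat g]$ on $B^4$ is unfolded. Hence there is exactly one, up to isometry.
\end{theorem}

This covers all invariant metrics of positive Ricci curvature on $S^3$. Indeed, for these $GF'$ decreases to $0$ and $FG'$ decreases from $0$.

The main difficulty is that the symbol of \eqref{Q} is $g_W^{-1}$ itself, so the equation degenerates where $J=0$. This danger is real. For $p,q\geq2$, the product of a line with the Ricci-flat cone over $S^p\times S^q$ has our symmetry, is singular, and has $J\equiv0$. We exclude such limits through a linear equation for $J$. The gradient estimate for the radii supplies exactly the sign that this equation needs. The scheme resembles the Dirichlet problem for maximal hypersurfaces \cite{BS}, with $J>0$ in the role of the spacelike condition.

We do not treat boundary metrics that are not monotone, and for $n\geq4$ we do not exclude additional folded fillings. We also make no claim about fillings that are not invariant; see \cite{De} on symmetry breaking.

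\subsection{Outline of the paper}
In Section \ref{s2} we derive the scalar equation and prove Theorem \ref{lock}. In Section \ref{s3} we show that unfolded fillings are uniformly equivalent to $g_0$. In Section \ref{s4} we use barriers to bound $W$ near the axes and near infinity. In Section \ref{s5} we invert the linearized operator and prove Theorem \ref{main} by continuity. Section \ref{s6} contains the proof of Theorem \ref{four}. An interior estimate is proved in Appendix \ref{app}.

\section{Reduction to a scalar equation}\label{s2}

In this section, we write down the Einstein equations for an invariant metric, compute boundary values, and prove Theorem \ref{lock}.

\subsection{Equations for the radii}
We call $\{\phi_1\phi_2=0\}$ the \emph{axes}, and the other points \emph{regular}. Set $p_1=p$, $p_2=q$ and
\[
u_i=\log\phi_i,\quad t_i=\phi_i^{-2},\quad \Omega=t_1+t_2,\quad (\phi_1,\phi_2)=(r\sin\theta,r\cos\theta),
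\]
\[
s=\frac{pu_1+qu_2}{N},\qquad y=\frac{\sqrt{pq}}{N}(u_1-u_2),\qquad \V=n+\frac1N\sum p_i(p_i-1)t_i .
\]
Then $\sum p_i\,du_i^2=N(ds^2+dy^2)$. We write
\[
m_{ij}=\langle\nabla u_i,\nabla u_j\rangle,\qquad P=|\nabla s|^2,\qquad X=\langle\nabla s,\nabla y\rangle,\qquad Y=|\nabla y|^2 .
\]
For $g_0$ we have $m_{ij}=1+\delta_{ij}t_i$, and $P$ and $Y$ equal
\[
P_0=1+\frac{p^2t_1+q^2t_2}{N^2},\qquad Y_0=\frac{pq}{N^2}\,\Omega=(N-1)(P_0-1)-(\V-n).
\]
In general we put
\[
\lambda_{ij}=m_{ij}-1-\delta_{ij}t_i,\qquad W=N(P-P_0)=\frac1N\sum p_ip_j\lambda_{ij}.
\]
These are smooth invariant functions. Indeed, $|\nabla\phi_i|=1$ where $\phi_i=0$, and $\langle\nabla\phi_1,\nabla\phi_2\rangle$ is odd in both variables on $\Sigma$.

On invariant functions, $\Delta=\Delta_\Sigma+N\langle\nabla s,\nabla\cdot\rangle$. Let $K$ be the Gauss curvature of $\Sigma$. The equation $\Ric=-ng$ is equivalent to
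\begin{gather}
\Delta u_i=n+(p_i-1)t_i,\quad\text{that is,}\quad \Delta s=\V,\quad \Delta y=-\tfrac12\V_y,\label{E1}\\
\nabla^2_\Sigma s+ds^2+dy^2=k\,g_\Sigma,\qquad Nk=K+n.\label{E2}
\end{gather}
The trace of \eqref{E2} gives $2k=\V-(N-1)P+Y$. Evaluating \eqref{E2} on $\nabla s$ then gives
\begin{equation}\label{dP}
dP=(Y+\V-nP)\,ds-2X\,dy .
\end{equation}
This is a Riemannian form of the Misner--Sharp mass identity \cite{MS}.

\subsection{Boundary values}
We use the following known result.

\begin{theorem}[boundary regularity, \cite{BH,CDLS,FG}]\label{reg}
Let $g$ be a filling of $[\hat g]$. After a change of collar that fixes $S^n$ pointwise, $g=x^{-2}(dx^2+g_x)$, where $g_x=\hat g-x^2S+o(x^2)$ is polyhomogeneous and $S$ is the Schouten tensor of $\hat g$. The function $x$ is uniquely determined by $g$ and $\hat g$.
\end{theorem}

If $g$ and $\hat g$ are invariant, uniqueness makes this collar equivariant. Let $S_1,S_2$ be the eigenvalues of $S$ along $S^p$ and $S^q$, and let $F_1=F$, $F_2=G$.

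\begin{lem}\label{bv}
For any invariant filling we have, uniformly as $x\to0$,
\[
x\phi_i\to F_i,\qquad xJ\to F'G-FG',\qquad x^{-2}\lambda_{ij}\to S_i+S_j+\frac{F_i'F_j'-\delta_{ij}}{F_iF_j}.
\]
\end{lem}

\begin{proof}
The functions $x\phi_i$ are the profiles of $g_x$, and $g_x\to\hat g$ smoothly. Moreover $x\partial_xu_i=-1-S_ix^2+o(x^2)$. Insert this into $d\phi_1\wedge d\phi_2$ and into $m_{ij}=(x\partial_xu_i)(x\partial_xu_j)+x^2\langle du_i,du_j\rangle_{g_x}$.
\end{proof}

For a monotone class we choose the representative with $F^2+G^2=1$ and use $\theta=\arctan(F/G)$ as coordinate. Then
\begin{equation}\label{normal}
\hat g=\hh^{-1}d\theta^2+\sin^2\theta\,g_{S^p}+\cos^2\theta\,g_{S^q},\qquad
\hh=1+c_*^{-1}\omega\sin^2\theta\cos^2\theta>0,
\end{equation}
where $c_*=pq/(N(N-1))$. The metric \eqref{normal} is smooth exactly when $\omega$ is a smooth function of $\sin^2\theta$. In this normalization $xr\to1$ and $J/r\to\sqrt\hh$.

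\begin{remark}\label{yamabe}
On the regular part of $S^n$, the representative with $F^pG^q=1$ has scalar curvature $N(\V-n)-N(y')^2$. Choose a monotone class with $y'=b$ on $\{|y|\le l\}$. The first Dirichlet eigenvalue of the conformal Laplacian on this set is at most $b^2(Cl^{-2}-N)+C(l)$. This is negative if $l$, and then $b$, is large.
\end{remark}

\subsection{The equation for $W$}
Subscripts $i,s,y$ on functions denote partial derivatives in $u_i,s,y$. Thus $\partial_i=E_i$, $\partial_s=E$ and
\begin{equation}\label{dy}
\partial_y=\frac{qE_1-pE_2}{\sqrt{pq}}=\frac{N\sin\theta\cos\theta\,\partial_\theta+(q\sin^2\theta-p\cos^2\theta)\,\partial_s}{\sqrt{pq}}.
\end{equation}
The equation of Theorem \ref{lock} is
\begin{equation}\label{Q}
\Q[W]:=LW+\mathcal N(W)=0,
\end{equation}
where
\begin{align*}
LW&=(\partial_s+2)(\partial_s+n)W+\sum t_i\big(W_{ii}+(p_i+1)W_i\big),\\
N\mathcal N(W)&=WW_{ss}-W_yW_{sy}+(W_s+nW)(W_{yy}-2NW)-W_s^2-\tfrac{N+2}{2}W_y^2 .
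\end{align*}

\begin{proof}[Proof of Theorem \ref{lock}]
For an unfolded filling, $(\phi_1,\phi_2):\Sigma\to\R^2$ is a proper local diffeomorphism, hence a diffeomorphism. This gives the identification. Now $(s,y)$ are coordinates on $\Sigma^+$, and \eqref{dP} says
\begin{equation}\label{XY}
X=-\tfrac12P_y,\qquad Y=P_s+nP-\V .
\end{equation}
Subtracting the same identities for $g_0$, we find
\begin{equation}\label{gWs}
g^{-1}=g_0^{-1}+\tfrac1N\big(W\,\partial_s\odot\partial_s-W_y\,\partial_s\odot\partial_y+(W_s+nW)\,\partial_y\odot\partial_y\big),
\end{equation}
where $a\odot b=\frac12(a\otimes b+b\otimes a)$. This is \eqref{gW}.

Now let $g=g_W$ for any $W$ with $g_W^{-1}>0$, so that \eqref{XY} holds. Put
\[
\psi=\tfrac12\log P,\qquad H=\frac{PY-X^2}{P^2}=2\psi_s+n-\V e^{-2\psi}-\psi_y^2,\qquad \rho=\frac{e^{Ns}}{\sqrt H}.
\]
The vector density $\nabla s\,dV_g$ has components $(\rho,-\rho\psi_y)$. So $\Delta s=\V$ reads
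\begin{equation}\label{div}
\rho_s-(\rho\psi_y)_y-\V e^{-2\psi}\rho=0 .
\end{equation}
Multiplied by $-2P^2H/\rho$, the left side becomes
\begin{equation}\label{calP}
\mathcal P[P]=PY_s+XY_y-2XX_s-2YX_y+Y(2\V-2NP-P_s)-2X^2,
\end{equation}
with $X,Y$ given by \eqref{XY}. Expanding gives $N\mathcal P[P_0+W/N]=\Q[W]$. Thus \eqref{Q} is equivalent to $\Delta s=\V$.

It remains to deduce the other Einstein equations from this one. Define $k$ by $2k=\V-(N-1)P+Y$. The tensor $\nabla^2_\Sigma s+ds^2+dy^2-kg_\Sigma$ is trace free, and it annihilates $\nabla s\neq0$ by \eqref{XY}. Hence it vanishes. Taking its divergence, we get
\[
\tfrac12\,d\Delta_\Sigma s+(K+\Delta_\Sigma s)\,ds+\Delta_\Sigma y\,dy=0 .
\]
Here $\Delta_\Sigma s=\V-NP$, $\V_s=-2(\V-n)$ and $P_s=2(k-P)$. So the two components of this identity are $Nk=K+n$ and $\Delta y=-\V_y/2$.
\end{proof}

By \eqref{XY}, an unfolded filling satisfies
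\begin{equation}\label{ode}
W_s+nW=N(Y-Y_0).
\end{equation}
Suppose that its conformal infinity is \eqref{normal}. By Lemma \ref{bv}, $r^2W$ converges uniformly as $r\to\infty$, and $Y/Y_0\to\hh$ along each regular ray. Then \eqref{ode} identifies the limit:
\begin{equation}\label{lim}
r^2W\to\omega(\theta)\quad\text{uniformly as }r\to\infty.
\end{equation}

\section{Uniform ellipticity}\label{s3}

In this section and the next, $g=g_W$ is an unfolded filling of \eqref{normal} unless stated otherwise. Constants depend only on $p,q$, a lower bound for $\hh$, and bounds for finitely many derivatives of $\omega$.

\subsection{Gradient estimates for the radii}
Let $\ell_i=1+\lambda_{ii}=(|\nabla\phi_i|^2-1)/\phi_i^2$ and $a_i=\nabla^2_\Sigma\phi_i/\phi_i$. By \eqref{E1}, the traces $h_i=\operatorname{tr}a_i$ are
\begin{equation}\label{h}
h_1=n-(p-1)\ell_1-qm_{12},\qquad h_2=n-(q-1)\ell_2-pm_{12}.
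\end{equation}
We also have
\begin{equation}\label{dl}
\phi_i\nabla\ell_i=2(a_i-\ell_i)\nabla\phi_i .
\end{equation}
In the next lemma the second fiber contributes with a good sign, as in \cite{DDSZ}. Bounds for $|\nabla\phi|^2-\phi^2$ are familiar for static metrics, see \cite{Qi}.

\begin{lem}\label{grad}
We have $\ell_i\le n/p_i$ and $\lambda_{ii}\le C(1+\phi_i^2)^{-1}$.
\end{lem}

\begin{proof}
We may take $i=1$. We have $|\nabla^2u_1|^2=|a_1-du_1^2|^2+pm_{11}^2+qm_{12}^2$. Bochner's formula, \eqref{E1} and \eqref{dl} therefore give
\begin{equation}\label{boch}
\Delta\ell_1+2\langle\nabla u_1,\nabla\ell_1\rangle=2|a_1|^2+2qm_{12}^2+2(p-1)\ell_1^2-2n\ell_1 .
\end{equation}
Since $\ell_1\to1$ at infinity, a supremum larger than $1$ is attained. At such a point the left side is nonpositive. This includes the case $\phi_1=0$, where the drift term extends as $2\nabla^2\ell_1(\nabla\phi_1,\nabla\phi_1)$. Also $\nabla\phi_1\ne0$ there, so $|a_1|^2\ge\ell_1^2$ by \eqref{dl}. Hence $\ell_1\le n/p$.

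By \eqref{h} and the Cauchy--Schwarz inequality, the right side of \eqref{boch} is at least $2n-2n\ell_1$. For $\Lambda=\phi_1^2\lambda_{11}$ this means
\[
\Delta\Lambda-2\langle\nabla u_1,\nabla\Lambda\rangle-2(p-1)t_1\Lambda\ge0\quad\text{on }\{\phi_1>0\}.
\]
Now $\Lambda=0$ where $\phi_1=0$, and $\limsup_{r\to\infty}\Lambda\le C$ by Lemma \ref{bv}. So $\Lambda\le C$.
\end{proof}

\begin{cor}\label{rough}
We have
\[
-C(1+r^{-2})\le W\le \frac{C}{1+r^2},\qquad P\ge\tfrac12P_0,\qquad g^{-1}\le Cg_0^{-1}.
\]
If $Y\ge\eta Y_0$ for a constant $\eta\ge0$, then $W\ge-(1-\eta)c_*\Omega$.
\end{cor}

\begin{proof}
By \eqref{gW}, $\partial_2(\phi_2^{q+1}W)=p\,\phi_2^{q+1}\lambda_{11}$. Moreover $\lambda_{11}>-1-t_1$, because $m_{11}>0$. We integrate from $\phi_2=0$ and use $p/(q+1)\le p^2/N$. Together with the symmetric argument, this gives
\[
-\frac{p_i^2}{N}(1+t_i)\le W\le\frac{C}{1+\phi_i^2},\qquad i=1,2.
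\]
The bounds for $W$ follow. Averaging the two lower bounds gives $P\geq P_0/2$.

The last assertion follows by integrating \eqref{ode} from $s=-\infty$. For $\eta=0$ it shows $P\ge1$. Since $N(P+Y)=pm_{11}+qm_{22}\le N+C\Omega$, we get $Y\le C\Omega$. Suppose that $t_2\le t_1$, and let $\beta=b_1du_2+b_2(du_1-du_2)$. Then
\[
|\beta|_g^2\le C\big((1+t_2)b_1^2+t_1b_2^2\big)\le C\big(b_1^2+t_1b_2^2+t_2(b_1-b_2)^2\big)=C|\beta|_{g_0}^2 .
\]
The case $t_1\le t_2$ is symmetric, and the two metrics agree along the orbits.
\end{proof}

\subsection{Equation of the Jacobian}

\begin{prop}\label{Jeq}
Let $g$ be any invariant metric with $\Ric=-ng$, and put $j=J/(\phi_1\phi_2)$. At regular points with $P>0$,
\begin{equation}\label{J}
\Delta J+\langle\X,\nabla J\rangle=VJ,
\end{equation}
where
\[
V=2n-\frac{qm_{22}\big(n-(p-1)\ell_1\big)+pm_{11}\big(n-(q-1)\ell_2\big)+2pq\,m_{12}^2}{NP}
\]
and $\X$ is a vector field with
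\[
|\X|^2=\frac{4m_{11}m_{22}}P,\qquad \langle\X,\nabla s\rangle=-2m_{12}-\frac{4pq}{N^2}\frac{j^2}{P}.
\]
\end{prop}

\begin{proof}
In an oriented orthonormal frame of $\Sigma$, let $D=\nabla_{e_1}-\mathrm i\nabla_{e_2}$, acting covariantly. We identify $\nabla f$ with $Df$. Then $\bar DDf=\Delta_\Sigma f$ and
\begin{equation}\label{ricid}
\bar DDDf=D\Delta_\Sigma f+2K\,Df .
\end{equation}
Put $U_i=Du_i$, $T=pU_1+qU_2$ and $m=m_{12}$. Then $U_1\bar U_2=m+\mathrm ij$ and $|T|^2=N^2P$. We define
\[
\X=-2NU_1U_2/T .
\]
In a frame with $T>0$ we have $\Im U_1=qj/T$ and $\Im U_2=-pj/T$. The two formulas for $\X$ follow.

By \eqref{E2}, $pa_1+qa_2=(K+n)g_\Sigma$. So $ph_1+qh_2=2(K+n)$, and for some $\tau$,
\[
DU_1=q\tau-U_1^2,\qquad DU_2=-p\tau-U_2^2,\qquad \bar DU_i=h_i-m_{ii}.
\]
From these relations and \eqref{h} we obtain in turn
\begin{align*}
D\ell_1&=(h_1-2\ell_1)U_1+q\tau\bar U_1,\\
2Dm&=(h_2-2m)U_1+(h_1-2m)U_2+\tau(q\bar U_2-p\bar U_1),\\
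Dh_1&=-\big[(p-1)(h_1-2\ell_1)+\tfrac q2(h_2-2m)\big]U_1-\tfrac q2(h_1-2m)U_2-q\tau(\tfrac12\bar T-\bar U_1),\\
2\bar D\tau&=-\tau\bar T+(h_2-2m)U_1-(h_1-2m)U_2 .
\end{align*}
The last line is \eqref{ricid} for $f=\phi_1$. The formula for $Dh_2$ follows by exchanging the factors and replacing $\tau$ by $-\tau$. Differentiating $J=\Im(D\phi_1\overline{D\phi_2})$ gives
\[
\Upsilon:=\frac{2\mathrm i\,DJ}{\phi_1\phi_2}=\tau\bar T+h_2U_1-h_1U_2 .
\]
Let $R=T+U_1+U_2+\X$, so that $TR=T^2+pU_1^2+qU_2^2-NU_1U_2$. Then
\begin{align*}
\Im\bar D\Upsilon&=\Im\big[\bar T\bar D\tau-\tau(p\bar U_1^2+q\bar U_2^2)+\bar U_2Dh_1-\bar U_1Dh_2\big]\\
&=-j\sum(p_i-1)(h_i-2\ell_i)-\Im(\tau\bar T\bar R).
\end{align*}
We substitute $\tau\bar T=\Upsilon-h_2U_1+h_1U_2$ and use
\[
\Im(\bar D\Upsilon+\Upsilon\bar R)=\frac{2}{\phi_1\phi_2}\big(\Delta J+\langle\X,\nabla J\rangle\big),
\]
\[
\Im(U_1\bar R)=\Big(q+1-\frac{2pm_{11}}{NP}\Big)j,\qquad \Im(U_2\bar R)=-\Big(p+1-\frac{2qm_{22}}{NP}\Big)j .
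\]
This gives \eqref{J} with
\[
V=\sum\big(h_i+(p_i-1)\ell_i\big)-\frac{qm_{22}h_1+pm_{11}h_2}{NP}.
\]
The stated form follows from \eqref{h} and $N^2P=p^2m_{11}+2pqm+q^2m_{22}$.
\end{proof}

\subsection{Lower bound for the Jacobian}
Let $\mm=\min\{1,\Omega\}$.

\begin{prop}\label{ell}
We have $C^{-1}g_0\le g\le Cg_0$.
\end{prop}

\begin{proof}
The Jacobian of $g_0$ is $\sqrt{1+r^2}$. By Corollary \ref{rough} it suffices to prove $J\ge c\sqrt{1+r^2}$.

\emph{Step 1: $J\geq cr$.} By \eqref{J}, $\Delta\log J\le V+|\X|^2/4$. We use $\ell_i\le m_{ii}$, $pm_{11}+qm_{22}\ge NP$ and $m_{11}m_{22}-m_{12}^2=j^2$. This gives
\[
\Delta\log J\le n+\frac{2pq}{N}\frac{j^2}{P}.
\]
Where $J\le r$ we have $j^2\le\Omega$, and so $j^2/P\le C\mm$. The function $\log r$ is convex in $(u_1,u_2)$, with nonnegative partial derivatives of sum $1$. Hence $\Delta\log r\ge n$ by \eqref{E1}, and
\begin{equation}\label{logJ}
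\Delta\log(J/r)\le C\mm\quad\text{on }\{J<r\}.
\end{equation}

Let $\chi_i=-(1+\phi_i^2)^{-1/4}$. We have $\Delta\phi_i^2\ge2n\phi_i^2+4|\nabla\phi_i|^2$, and $|\nabla\phi_i|^2\le n(1+\phi_i^2)$ by Lemma \ref{grad}. Therefore
\[
\Delta\chi_i\ge\tfrac14(1+\phi_i^2)^{-5/4}\Big(\phi_i^2+\frac{|\nabla\phi_i|^2}{1+\phi_i^2}\Big).
\]
We claim that $\Delta(\chi_1+\chi_2)\ge c\mm$. Assume $\phi_1\le\phi_2$. The claim is clear if $\phi_1\ge1$. Otherwise we use
\[
c\le\phi_1^2P\le|\nabla\phi_1|^2+\phi_1^2m_{22}.
\]
The last term is at most $|\nabla\phi_2|^2$ if $\phi_2\le1$, and at most $C\phi_1^2$ if $\phi_2\ge1$. This proves the claim.

By \eqref{logJ}, for a large constant $B$ the function $f=\log(J/r)-B(\chi_1+\chi_2)$ satisfies $\Delta f\le-\mm$ on $\{f<0\}$. By continuity this includes points on the axes. So $f$ has no negative minimum. It tends to $+\infty$ at the origin, and $\liminf_{r\to\infty}f\geq\frac12\log\min\hh$. Hence $f\ge-C$.

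\emph{Step 2: $J\geq c$ on $\{r\le1\}$.} Let $\Gamma=\exp(Be^s)$ with a new constant $B$. Consider a minimum point of $J/\Gamma$ on $\{r\le1\}$. It suffices to show $J\geq c$ at this point. This is known if $r=0$ or $r=1$. Any other minimum point is regular, since $e^s=\phi_1^{p/N}\phi_2^{q/N}$ has infinite normal derivative along the axes. At such a point, Lemma \ref{grad} and $2pq\ge N$ give
\[
\Gamma^{-1}\big(\Delta\Gamma+\langle\X,\nabla\Gamma\rangle\big)\le V\le2n-m_{12}^2/P .
\]
With $b=Be^s$, the left side is $b(P+\V+\langle\X,\nabla s\rangle)+b^2P$. Hence
\[
bP\Big(1-\frac{j^2}{P^2}\Big)+\frac{(bP-m_{12})^2}{P}\le2n .
\]
From $P\ge P_0/2$ we get $e^sP\ge c$ and $j^2/P^2\le CJ^2$. Choose $B$ so that $bP\geq4n$. Then $CJ^2\ge1/2$ at the minimum point.
\end{proof}

\section{Barriers and a priori estimates for $W$}\label{s4}

In this section, we bound $W$ and all its derivatives. We use the following contact principle. If $\underline W$ touches $W$ from below, then $\Q[\underline W]\le0$ at the point of contact, because the two functions have the same $1$-jet there and $g_W^{-1}>0$. The opposite inequality holds for contact from above.

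\subsection{Barriers near the axes}

\begin{lem}\label{bar1}
There is $\delta\in(0,\frac12)$ such that $-W\le C\,\Omega^{1-\delta}(1+r^2)^{-\delta}$.
\end{lem}

\begin{proof}
By Proposition \ref{ell} and Corollary \ref{rough}, $-W\le(1-\eta)c_*\Omega$ for some $\eta>0$. Let $\Xi=(1+r^2)\Omega\geq1$, $\Phi=\Omega\,\Xi^{-\delta}$ and $A=\sup(-W/\Phi)$. The quotient vanishes on the axes. By \eqref{lim}, its upper limit at infinity is at most $\max|\omega|$. So we may assume that $A>0$ is attained at a regular point. At that point
\[
A\Phi=\vartheta c_*\Omega\quad\text{with }0<\vartheta\le1-\eta,
\]
and the contact principle gives
\begin{equation}\label{ab}
0\ge\frac{\Q[-A\Phi]}{A\Phi\Omega}=\mathfrak a+\vartheta\mathfrak b,\qquad
\mathfrak a=-\frac{L\Phi}{\Phi\Omega},\quad \mathfrak b=\frac{c_*\mathcal N(\Phi)}{\Phi^2}.
\end{equation}
Put $\xi_i=t_i/\Omega$ and $\nu=\sum(p_i-1)\xi_i$. In \eqref{a} and \eqref{b} below, the constants depend only on $p$ and $q$.

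The function $\varphi=\log\Phi$ satisfies $\varphi_s+2=2\delta/(1+r^2)$. Up to errors $O(\phi_i^2/(1+r^2))$, we have $\varphi_i=-2(1-\delta)\xi_i$ and $\varphi_{ii}=4(1-\delta)\xi_1\xi_2$. Hence
\begin{equation}\label{a}
\mathfrak a=(1-\delta)\Big(2\sum(p_i-1)\xi_i^2+4\delta\sum\xi_i^3\Big)+O(\Xi^{-1})\ge c(\nu^2+\delta)-C\Xi^{-1}.
\end{equation}

Next, $c_*\Omega^2(\mathfrak a+\mathfrak b)=\Q[-A\Phi/\vartheta]=N\mathcal P[P_\flat+\Pi]$ at our point, where
\[
P_\flat=P_0-\frac{c_*\Omega}N=1+\frac{\V-n}{N-1},\qquad \Pi=\frac{c_*\Omega-A\Phi/\vartheta}{N}.
\]
The $2$-jet of $\Pi$ at the point is $O(\delta\Omega)$. For $P_\flat$, formula \eqref{XY} gives $Y=0$ and $X_s=-2X$. So $\mathcal P[P_\flat]=2X^2\ge0$. Now \eqref{calP} is a quadratic form in the $2$-jet of $(P,\V)$, and the $2$-jet of $(P_\flat,\V)-(1,n)$ is $O(\nu\Omega)$. Therefore
\[
\mathcal P[P_\flat+\Pi]\ge(\partial_s+2)(\partial_s+n)\Pi-C(\delta\nu+\delta^2)\Omega^2 .
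\]
The first term on the right is $O(\Omega/(1+r^2))$, by the formula for $\varphi_s$. We obtain
\begin{equation}\label{b}
\mathfrak a+\mathfrak b\ge-C(\delta\nu+\delta^2+\Xi^{-1}).
\end{equation}

Write $\mathfrak a+\vartheta\mathfrak b=(1-\vartheta)\mathfrak a+\vartheta(\mathfrak a+\mathfrak b)$, and fix $\delta$ small in terms of $\eta$. Then \eqref{ab}--\eqref{b} give $0\ge c\eta\delta/2-C\Xi^{-1}$. So $\Xi\le C$ at the point, and $A\le c_*\Xi^\delta\le C$.
\end{proof}

\begin{lem}\label{bar2}
We have $|W|\le C\mm$.
\end{lem}

\begin{proof}
By Corollary \ref{rough}, it remains to prove $-W\le C$ on $\{r\le1\}$. There $\Phi=2-e^{\delta s}$ takes values in $[1,2]$. Let $A$ be the maximum of $-W/\Phi$ on this set. We may assume that $A>0$ and that it is attained where $r<1$. The point is regular, because $e^{\delta s}$ leaves the axes, including the origin, with infinite slope. We have $|\mathcal N(\Phi)|\le C$ and
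\[
-L\Phi\ge c\,e^{\delta s}\Omega-4n\ge c\,\Omega^{1-\delta/2}-4n .
\]
So $\Q[-A\Phi]\le0$ gives $c\,\Omega^{1-\delta/2}\le4n+CA$. On the other hand, $A\le-W\le C\Omega^{1-\delta}$ by Lemma \ref{bar1}. Hence $\Omega\le C$ and $A\le C$.
\end{proof}

\subsection{Derivative estimates}
The operator $t_i(\partial_i^2+(p_i+1)\partial_i)$ is the radial Laplacian of $\R^{p_i+3}$. As in \cite{DDSZ,LL}, we remove the singular coefficients by raising the dimension. We regard $W$ as a function on $\widetilde M=\R^{p+3}\times\R^{q+3}$, with its hyperbolic metric $\tilde g_0$. Then $L=\Delta_{\tilde g_0}-2\partial_s+2n$, and \eqref{Q} is a quasilinear equation with smooth coefficients. Its symbol is \eqref{gWs} with $\tilde g_0$ in place of $g_0$.

We cover $\widetilde M$ by charts of fixed size in which $\tilde g_0$ and its inverse are bounded in every $C^k$. Around a point with $r=r_0\ge2$ we use $\log(r/r_0)$ and normal coordinates of the sphere dilated by $r_0$. On each chart $\mm$ is comparable to a constant $\mu\le1$. By \eqref{dy}, the vector fields $\partial_s$ and $\mu^{1/2}\partial_y$ are bounded in every $C^k$. Each term of $\mathcal N$ contains $\partial_y$ at most twice. Hence, for $v=W/\mu$,
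\begin{equation}\label{chart}
\mu^{-1}\Q[\mu v]=\big(a_0(x,v)+A(x)\cdot\partial v\big)^{\alpha\beta}\partial_{\alpha\beta}v+b(x,v,\partial v).
\end{equation}
Here $a_0$ is affine in $v$, and $b$ is a polynomial of degree at most two in $(v,\partial v)$. All coefficients are bounded in every $C^k$, uniformly over the charts.

\begin{lem}\label{Ck}
For every $k$ we have $|\nabla^kW|_{\tilde g_0}\le C_k\mm$.
\end{lem}

\begin{proof}
We apply Lemma \ref{interior}. The function $v$ is bounded by Lemma \ref{bar2}, and the symbol is uniformly elliptic by Proposition \ref{ell}. In particular $A\cdot\partial v$ is bounded. By \eqref{gWs},
\[
A\cdot\beta=\frac\mu N\,\partial_y\odot\iota_\beta(\partial_s\wedge\partial_y)
\]
for every covector $\beta$. Thus $|A|\le C\mu|\partial_y||\partial_s\wedge\partial_y|$. At regular points the gradient of $v$ lies in the plane of $\partial_s$ and $\partial_y$, so $|\iota_{dv}(\partial_s\wedge\partial_y)|=|dv||\partial_s\wedge\partial_y|$. It follows that $|A||\partial v|\le C|A\cdot\partial v|\le C$.
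\end{proof}

\subsection{Barriers near infinity}
Let $C^{k,\alpha}_\kappa$ be the space of invariant functions $f$ on $\widetilde M$ with $(1+r^2)^{\kappa/2}f\in C^{k,\alpha}(\tilde g_0)$. Let $W_\omega$ be $\omega r^{-2}$ times a fixed radial cutoff that vanishes for $r\le1$ and equals $1$ for $r\ge2$.

\begin{prop}\label{apriori}
For every $k$ we have $\|W-W_\omega\|_{C^{k,\alpha}_{5/2}}\le C_k$.
\end{prop}

\begin{proof}
On $\{\phi_1,\phi_2\ge\epsilon\}$ we have $|W|\le C\epsilon^{-2}(1+r^2)^{-\delta}$ for $0<\epsilon<1$, by Corollary \ref{rough} and Lemma \ref{bar1}. Every point is within distance $C\epsilon$ of this set, and $|\nabla W|\le C$. So $W\to0$ as $r\to\infty$, at a rate that depends only on the data.

For large $R$ and $0<\epsilon<1$, let
\[
A=\sup_{r\ge R}r^{5/2}\big(W-(\omega+\epsilon)r^{-2}\big).
\]
If $A>0$, it is attained, by \eqref{lim}. If it is attained on $\{r=R\}$, then $A\le CR^{5/2}$. Otherwise put $b=Ar^{-5/2}$ at the maximum point. Since $(2-\frac52)(n-\frac52)\le-\frac14$, the contact principle on $\widetilde M$ gives
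\[
0\le\Q\big[(\omega+\epsilon)r^{-2}+Ar^{-5/2}\big]\le-\tfrac14b+C(r^{-4}+r^{-2}b+b^2).
\]
We can fix $R$, depending only on the data, so that $r^{-2}$ and $b\le|W|+Cr^{-2}$ are small. Then $b\le Cr^{-4}$, and so $A\le C$. The lower bound is proved in the same way. Letting $\epsilon\to0$ gives $|W-W_\omega|\le C(1+r)^{-5/2}$.

By \eqref{chart} and Lemma \ref{Ck}, $W-W_\omega$ solves a uniformly elliptic linear equation whose coefficients are bounded in every $C^k$. Its right side is $-\Q[W_\omega]$, which is $O(r^{-4})$ with all derivatives. Schauder estimates complete the proof.
\end{proof}

\section{Existence and uniqueness of unfolded fillings}\label{s5}

In this section, we prove Theorem \ref{main}. We work in $\mathcal B=C^{2,\alpha}_{9/4}$. By \eqref{chart} and $\mm\ge(1+r^2)^{-1}$, the map $(\sigma,v)\mapsto\Q[\sigma W_\omega+v]$ is smooth from $\R\times\mathcal B$ to $C^{0,\alpha}_{9/4}$.

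For $W\in W_\omega+\mathcal B$, formulas \eqref{dy} and \eqref{gWs} give
\begin{equation}\label{asy}
g_W^{-1}=g_0^{-1}+(\hh-1)r^{-2}\,\partial_\theta\otimes\partial_\theta+O(r^{-1/4})\quad\text{in }C^{1,\alpha}.
\end{equation}
So $g_W^{-1}>0$ is an open condition. If it holds and $\Q[W]=0$, then $W$ is smooth by elliptic regularity. By Theorem \ref{lock} and \eqref{asy}, with $x=1/r$, the metric $g_W$ is then an unfolded filling of \eqref{normal}. Conversely, by Proposition \ref{apriori}, every unfolded filling arises in this way.

\begin{prop}[nondegeneracy]\label{nondeg}
At every such solution $W$, the linearization $\mathcal A:\mathcal B\to C^{0,\alpha}_{9/4}$ of $\Q$ is an isomorphism.
\end{prop}

\begin{proof}
Let $\Psi_\kappa=(1+r^2)^{-\kappa/2}$. By Proposition \ref{apriori}, the $2$-jet of $W$ in the variables $(s,y)$ is $O(r^{-1/2})$. Hence
\[
\mathcal A\Psi_\kappa=\big((\kappa-2)(\kappa-n)+o(1)\big)\Psi_\kappa\quad\text{as }r\to\infty .
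\]
Choose a compactly supported invariant function $\zeta$ such that $(\mathcal A-\zeta)\Psi_\kappa\le-c\Psi_\kappa$ for $\kappa=\frac{17}8$ and $\kappa=\frac94$. The first barrier shows that $\mathcal A-\zeta$ is injective. The second, with an exhaustion and Schauder estimates, shows that it is surjective. So $\mathcal A$ is Fredholm of index zero.

Let $\mathcal Af=0$ and $2<\kappa<n$. Near infinity we compare $f$ with $C\Psi_\kappa+\epsilon\Psi_{17/8}$ and let $\epsilon\to0$. This shows that $f$ and its derivatives are $O(r^{-\kappa})$. Let a dot denote the variation in the direction $f$. Then
\[
\dot\psi=\frac f{2NP},\qquad \dot H=2\big(\dot\psi_s-\psi_y\dot\psi_y+\V e^{-2\psi}\dot\psi\big),\qquad\dot\rho=-\frac{\rho\dot H}{2H}.
\]
We linearize \eqref{div} and multiply by $\dot\psi$. The result is
\begin{equation}\label{energy}
\partial_s(\dot\psi\dot\rho)-\partial_y\big(\dot\psi(\dot\rho\psi_y+\rho\dot\psi_y)\big)=-\rho\Big(\frac{\dot H^2}{4H}+\dot\psi_y^2+2\V e^{-2\psi}\dot\psi^2\Big).
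\end{equation}
On $\R^{n+1}$ the left side is $\operatorname{div}(\dot\psi Z)\,dV_g$, where $Z\,dV_g$ is the variation of $\nabla s\,dV_g$. We have $|Z|\le C|\dot g|\sqrt P$, $|\dot g|\le C(1+r)^{2-\kappa}$ and $P\ge\frac12$. So $|\dot\psi Z|\le C(1+r)^{2-2\kappa}$.

Now integrate \eqref{energy}. The axes have codimension at least two, so they give no boundary term. The flux through $\{r=R\}$ is $O(R^{n+2-2\kappa})$. Since $n>2$, this tends to zero for $\kappa$ close to $n$. As $\V>0$, we conclude that $\dot\psi=0$, that is, $f=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\sigma\in[0,1]$, the datum $\sigma\omega$ corresponds to $1+\sigma(\hh-1)\geq\min\hh$. Let
\[
\mathcal S=\big\{(\sigma,v)\in[0,1]\times\mathcal B:\ W=\sigma W_\omega+v\text{ has }g_W^{-1}>0\text{ and }\Q[W]=0\big\}.
\]
By Proposition \ref{apriori}, the functions $v$ are bounded in $C^{3,\alpha}_{5/2}$, which embeds compactly in $\mathcal B$. By Proposition \ref{ell}, the condition $g_W^{-1}>0$ passes to limits. So $\mathcal S$ is compact. By Proposition \ref{nondeg} and the implicit function theorem, the projection $\mathcal S\to[0,1]$ is a local homeomorphism. All its fibers therefore have the same cardinality.

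The only filling of the round class is hyperbolic space \cite{AD,LQS}. Its exponential map at the origin is equivariant, so $W=0$. Thus the fiber over $0$ is one point, and so is the fiber over $1$. By Theorem \ref{lock}, $W$ determines the filling.
\end{proof}

\section{Ruling out folds in dimension four}\label{s6}

In this section $p=q=1$, and $g$ is any invariant filling of a monotone class. Now $\V=3$, $m_{12}=P-Y$, and $y$ is harmonic. Put
\[
\Theta=Y+3-3P=3-2P-m_{12}=-2Y-3\lambda_{12}.
\]
Then $k=P+\Theta/2$, and \eqref{dP} reads $dP=\Theta\,ds-2X\,dy$. The Gauss curvature of $e^{-2s}g_\Sigma$ is $e^{2s}\Theta$. A related bound for the curvature of the orbit space of a closed toric Einstein manifold appears in \cite{CD}.

\begin{lem}\label{Theta}
We have $\Theta<0$ on $\Sigma^+$. In particular $P>1$.
\end{lem}

\begin{proof}
At the axes $P\to\infty$ while $m_{12}$ stays bounded, so $\Theta\to-\infty$. Near infinity, monotonicity gives $Y\ge cx^2$. Also $\lambda_{12}=o(x^2)$ by Lemma \ref{bv}, because in dimension three $S_1+S_2$ is the sectional curvature $-F'G'/(FG)$. So $\Theta<0$ outside a compact subset of $\Sigma^+$.

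Bochner's formula and \eqref{E2} give
\begin{align*}
\tfrac12\Delta P&=(k-P)^2+(k-Y)^2+4X^2+2P^2-3P,\\
\tfrac12\Delta Y&=|\nabla_\Sigma^2y|^2+2X^2+2Y^2-3Y .
\end{align*}
Let $B=\nabla^2_\Sigma y+3Xg_\Sigma$. Then $\operatorname{tr}B=4X$ and $|\nabla^2_\Sigma y|^2=10X^2-2\det B$. Hence
\[
\Delta\Theta=\Theta^2+12(P-1)\Theta-4\det B .
\]
For $\Psi=e^{3s}\Theta$ we obtain
\[
\nabla\Psi=2e^{3s}B(\nabla y),\qquad \Delta\Psi-6\langle\nabla s,\nabla\Psi\rangle=Y\Psi-4e^{3s}\det B .
\]
For every unit vector $e$ we have $\det B\le4X\,B(e,e)$. Taking $e$ parallel to $\nabla y$ gives $\det B\le4|\nabla s||B(\nabla y)|$. This also holds where $\nabla y=0$, since then $X=0$. Therefore
\[
\Delta\Psi+14|\nabla s||\nabla\Psi|\ge Y\Psi .
\]
By the strong maximum principle, $\Psi$ has no nonnegative maximum.
\end{proof}

We conclude with an argument of Rad\'o--Kneser--Choquet type.

\begin{proof}[Proof of Theorem \ref{four}]
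Consider
\[
I=\frac X\Theta=\frac{m_{11}-m_{22}}{12-2m_{11}-2m_{22}-8m_{12}}.
\]
This function extends smoothly to $\Sigma\setminus\{0\}$ and is constant on each axis.

Let $j_0=ds\wedge dy/dA=-J/(2\phi_1\phi_2)$. At a point of $\Sigma^+$ with $J=0$, choose an oriented frame with $\nabla s=\sqrt P\,e_1$. Write $\nabla y=\alpha\nabla s$, and let $y_{ab}$ be the components of $\nabla_\Sigma^2y$. By \eqref{E2}, $\nabla^2_\Sigma s=\operatorname{diag}(\Theta/2-Y,\,k)$. Differentiating, we find
\begin{align*}
dj_0&=\sqrt P\,\big(y_{12},\ y_{22}-\alpha k\big),\\
\Theta\,dX-X\,d\Theta&=\sqrt P\,(\Theta-2Y)\big(y_{11}+\alpha(k+2P),\ y_{12}\big).
\end{align*}
Since $y_{11}+y_{22}=-2\alpha P$, this says $\Theta^2dI=(\Theta-2Y)\,{*dj_0}$. By Lemma \ref{Theta},
\begin{equation}\label{dI}
dI=\gamma\,{*dJ}\quad\text{on }\{J=0\}\cap\Sigma^+,\qquad \gamma=\frac{2Y-\Theta}{2\phi_1\phi_2\Theta^2}>0 .
\end{equation}

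Suppose that $\mathcal D=\{J<0\}\cap\Sigma^+$ is not empty. We have $J>0$ at the origin and, by Lemma \ref{bv}, near infinity. So $\mathcal D$ is relatively compact in $\Sigma\setminus\{0\}$. Einstein metrics and their Killing fields are real analytic. Hence $\partial\mathcal D$ consists of finitely many arcs in the axes and in $\{J=0\}\cap\Sigma^+$, and at least one arc is of the second kind. By Stokes' theorem and \eqref{dI},
\[
0=\int_{\partial\mathcal D}dI=\int_{\partial\mathcal D\cap\Sigma^+}\gamma\,\partial_\nu J,
\]
where $\nu$ is the outer normal. Hopf's lemma, applied to \eqref{J}, gives $\partial_\nu J>0$ at the smooth points of these arcs. This is a contradiction, so $J\ge0$.

The coefficients $\X$ and $V$ of \eqref{J} are locally bounded on $B^4\setminus\{0\}$, including along the axes. The strong maximum principle now gives $J>0$. Uniqueness follows from Theorem \ref{main}.
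\end{proof}

\appendix
\section{An interior regularity estimate}\label{app}

\begin{lem}\label{interior}
Let $v$ be a smooth solution, on the Euclidean ball $B_2$, of
\[
\big(a_0(x,v)+A(x)\cdot\partial v\big)^{\alpha\beta}\partial_{\alpha\beta}v+b(x,v,\partial v)=0,
\]
with coefficients as in \eqref{chart}. Suppose that $|v|\le\Lambda$ and $|A||\partial v|\le\Lambda$, and that the eigenvalues of $a_0+A\cdot\partial v$ lie in $[\Lambda^{-1},\Lambda]$. Then $\|v\|_{C^k(B_1)}\le C_k$, where $C_k$ depends only on $k$, $\Lambda$, the dimension and the bounds for the coefficients.
\end{lem}

\begin{proof}
We have $|b|\le C(1+|\partial v|^2)$. The Krylov--Safonov estimate for bounded solutions with quadratic growth in the gradient \cite{Tr} bounds $v$ in $C^{\alpha}(B_{3/2})$ for some $\alpha>0$.

We also use the Ladyzhenskaya--Ural'tseva estimate \cite[Theorem 13.6]{GT}. It bounds an interior H\"older norm of $\partial v$ in terms of the $C^1$ norm of $v$, the ellipticity, and $C^1$ bounds for the coefficients. To apply it, we compose the leading matrix with a fixed smooth map into the positive matrices that is the identity on those with eigenvalues in $[\Lambda^{-1},\Lambda]$. By this estimate and Schauder theory, it suffices to bound $\sup_{B_{3/2}}(\frac32-|x|)|\partial v|$.

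Suppose that this supremum tends to infinity along a sequence of solutions $v_l$, and let $x_l$ be a maximum point. Put $\epsilon_l=|\partial v_l(x_l)|^{-1}$ and $\tilde v_l(x)=v_l(x_l+\epsilon_lx)$. For large $l$ we have $|\partial\tilde v_l|\le2$ on $B_1$, and $|\partial\tilde v_l(0)|=1$. The oscillation of $\tilde v_l$ on $B_1$ tends to zero by the H\"older bound.

The function $\tilde v_l$ solves an equation of the same form, with $\tilde A_l(x)=\epsilon_l^{-1}A_l(x_l+\epsilon_lx)$. By hypothesis $|\tilde A_l(0)|\le\Lambda$. The derivatives of $\tilde A_l$ are bounded, and so are the other rescaled coefficients. Hence $\tilde v_l$ is bounded in $C^{1,\alpha'}(B_{1/2})$ for some $\alpha'>0$. A subsequence converges in $C^1$ to a constant. This contradicts $|\partial\tilde v_l(0)|=1$.
\end{proof}

\end{document}
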